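# Equidistribution of preimages on higher-dimensional Berkovich spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the $p$-adic Brolin theorem of Favre and Rivera-Letelier to endomorphisms of large topological degree of normal projective varieties of any dimension. There is no hypothesis on the reduction. We determine the exceptional set exactly and obtain an exponential rate of convergence. This proves Gignac's equidistribution conjecture whenever the characteristic of the ground field does not divide the degree, in particular over $\mathbb C_p$. We also show that the conjecture, as stated, fails in every positive characteristic.

## 1. Introduction

Let $K$ be an algebraically closed field, complete for a non-archimedean absolute value, which may be trivial. Varieties are integral, and closed subsets of varieties are Zariski closed. We write $X^{\rm an}$ for the Berkovich analytification.

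A set $Z$ is *totally invariant* under $f:X\to X$ if $f^{-1}(Z)=Z$. The map $f$ is *polarized of degree* $d\ge2$ if $f^*\mathcal L\simeq\mathcal L^{d}$ for some ample $\mathcal L$. A polarized map has a canonical probability measure on $X^{\rm an}$, its Chambert-Loir measure [CL].

### Previous results

Let $R$ be a rational map of degree $D\ge2$ over $\mathbb C_p$. Favre and Rivera-Letelier [FR1] proved that $D^{-n}R^{n*}\delta_x$ converges, for every non-exceptional $x$, to a mixing measure whose support is the Julia set. On $\mathbb P^1$ this is now known over every $K$ ([FR2]; see also [BR]), and there are quantitative versions [Ok].

Over $\mathbb C$, the higher-dimensional theorem is due to Briend–Duval [BD] and Dinh–Sibony [DS1], after work of Fornæss–Sibony. Exponential rates on $\mathbb P^k(\mathbb C)$ are proved in [DS2].

Gignac [Gi] conjectured the non-archimedean analogue for flat polarized maps. It predicts that the preimages of any $x\in X^{\rm an}$ equidistribute to the Chambert-Loir measure of the smallest totally invariant closed set containing $x$, in the sense of Theorem B below. To my knowledge, the best results in dimension at least two are the following.

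* Gignac [Gi] treats maps of good reduction, when the residue characteristic does not divide $d$ and the *reduction* of $x$ is not exceptional. Over trivially valued fields he also treats divisorial points and, more generally, tame points.
* Xie [Xi, Theorem 1.22 and §5.6] obtains equidistribution for endomorphisms of large topological degree with good reduction.
* The arithmetic equidistribution theorems treat Galois orbits of generic sequences of small points. They hold over number fields [Yu], and at fully transcendental valuations of finitely generated fields [GSYY].

### Notation

Fix an embedding $X\subset\mathbb P^r$, and put $L=\mathcal O_X(1)$ and $k=\dim X$. For a form $P$ of degree $m$, let $\|P\|$ be the largest absolute value of its coefficients, and put $|P|(x)=|P(x)|/\max_i|x_i|^m$.

A *test function* is a real linear combination of functions
$$\varphi=\log\max_j c_j|P_j|, \tag{1}$$
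where $c_j>0$ and the $P_j$ are finitely many forms of the same degree without common zero on $X$. Test functions are dense in $C^0(X^{\rm an})$ by the Stone–Weierstrass theorem. Indeed, the $\mathbb Q$-span of the functions (1) contains the constants, separates points and is stable under $\max$.

For a closed subset $Z$, choose forms $P_j$ of the same degree, with $\|P_j\|\le1$, that generate its reduced ideal sheaf. Put
$$\ell_Z=1-\log\max_j|P_j|\ :\ X^{\rm an}\to[1,\infty],\qquad \ell_\emptyset=1 .$$
This function plays the role of $1+\log(1/\operatorname{dist}(\cdot,Z))$. It is infinite exactly on $Z^{\rm an}$.

For a finite surjective $f:X\to X$ of degree $D$, put
$$\Delta_n=\big(L\cdot(f^{n*}L)^{k-1}\big),\qquad d(f)=D\big/\limsup_n\Delta_n^{1/n}.$$
The number $d(f)$ does not depend on $L$. The condition $d(f)>1$ says that the topological degree exceeds the $(k-1)$-st dynamical degree. If $f$ is polarized of degree $d$, then $D=d^k$ and $d(f)=d$.

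For a finite surjective $g:Y\to X$, let $q(g)$ be the least power $q$ of the characteristic exponent of $K$ such that the $q$-th power of every element of $K(Y)$ is separable over $g^*K(X)$. This is submultiplicative under composition, so
$$\iota(f)=\lim_n q(f^n)^{1/n}$$
exists. We have $\iota(f)=1$ when $f$ is separable, hence always in characteristic zero.

Finally, $\nu_{n,x}=D^{-n}f^{n*}\delta_x$ is the probability measure on $f^{-n}(x)$ that counts preimages with multiplicity; see §2.

### Results

**Theorem A.** *Let $X$ be a normal projective variety of dimension $k\ge1$ over $K$. Let $f:X\to X$ be finite and surjective, with $d(f)>\iota(f)$. Then $X$ has a largest proper totally invariant closed subset $\mathcal E$, and there is a Radon probability measure $\mu$ on $X^{\rm an}$ with the following properties.*

1. *There is $\gamma>1$ such that, for every test function $\varphi$,*
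$$|\nu_{n,x}(\varphi)-\mu(\varphi)|\le C_\varphi\,\gamma^{-n}\,\ell_{\mathcal E}(x)\qquad(x\in X^{\rm an},\ n\ge0).$$
*A Radon probability measure $\rho$ satisfies $D^{-n}f^{n*}\rho\to\mu$ if and only if $\rho(\mathcal E^{\rm an})=0$.*

2. *For each $\lambda$ with $1<\lambda<d(f)/\iota(f)$, there is a proper closed set $E_\lambda$ with $f(E_\lambda)\subset E_\lambda$ such that, for every test function $\varphi$,*
$$|\nu_{n,x}(\varphi)-\mu(\varphi)|\le C_{\varphi,\lambda}\,\lambda^{-n}\,\ell_{E_\lambda}(x)\qquad(x\in X^{\rm an},\ n\ge0).$$

3. *We have $f^*\mu=D\mu$ and $f_*\mu=\mu$, and $\mu(Z^{\rm an})=0$ for every proper closed $Z$. The measure is exponentially mixing: for $\lambda$ and $\varphi$ as in part 2 and continuous $\psi$,*
$$|\mu(\varphi\cdot\psi\circ f^n)-\mu(\varphi)\mu(\psi)|\le C_{\varphi,\lambda}\,\lambda^{-n}\|\psi\|_\infty .$$

4. *A point lies in $\operatorname{supp}\mu$ if and only if each of its neighbourhoods $U$ satisfies $\bigcup_nf^n(U)\supset X^{\rm an}\setminus\mathcal E^{\rm an}$.*

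5. *If $f$ is polarized, then $\mu$ is its Chambert-Loir measure.*

The setting of [FR1] is $X=\mathbb P^1$, $K=\mathbb C_p$. Theorem A applies to every endomorphism of degree at least two of $\mathbb P^k_{\mathbb C_p}$, whatever its reduction and whether or not $p$ divides the degree.

The threshold $d(f)$ in part 2 is optimal for separable maps. Take $f=[x_0^d:\dots:x_k^d]$ and $\varphi=\max(\log|x_1|,-1)$, with coordinates normalized by $\max|x_i|=1$. For every $x$ with $0<|x_1|<1$ we have $\nu_{n,x}(\varphi)=d^{-n}\log|x_1|$ for large $n$. So no $\lambda>d$ is possible.

**Theorem B.** *Let $f$ be a polarized endomorphism of degree $d$ of a projective variety $X$, with $\operatorname{char}K\nmid d$. Assume that $f$ is flat or that $X$ is normal. Let $x\in X^{\rm an}$, and let $Y$ be the smallest totally invariant closed set with $x\in Y^{\rm an}$. Let $Y_0$ be an irreducible component of $Y$ with $x\in Y_0^{\rm an}$, and let $m\geq 1$ satisfy $f^{-m}(Y_0)=Y_0$.*

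*Then $\nu_{mn,x}$ converges to the Chambert-Loir measure of $f^m|_{Y_0}$, exponentially fast on test functions.*

Gignac's conjecture is this convergence for flat $f$, with no condition on the characteristic. The condition cannot be dropped.

**Theorem C.** *For every prime $p$ there is an abelian threefold $A$ over $\overline{\mathbb F}_p$ with the following property. Let $K$ be nontrivially valued of characteristic $p$. Then some $x\in A(K)$ lies in no proper closed subset totally invariant under $[p]$, and yet its iterated preimages under $[p]$ do not equidistribute to the Chambert-Loir measure. The same holds for some point of $A^{\rm an}$ over the trivially valued field $\overline{\mathbb F}_p$.*

### Method

The outline follows Dinh and Sibony [DS2]. One bounds multiplicities off an invariant set, applies a Łojasiewicz inequality, and shows that most backward orbits leave the invariant set.

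Their central step uses exponential integrability of quasi-plurisubharmonic functions and regularization by automorphisms of $\mathbb P^k(\mathbb C)$. We replace it by an algebraic argument. Near two given points, $D^n\nu_{n,x}(\varphi)$ equals $\log|H(x)|$ for a single rational function $H$ of degree $O(\Delta_n)$. A Harnack inequality then compares the two values.

## 2. Preliminaries

### Pulling back points

Let $g:Y\to X$ be a finite surjective morphism of projective varieties, with $X$ normal. Let $s$ be its separable degree. Let $M$ be a normal closure of $K(Y)/K(X)$, let $G=\operatorname{Aut}(M/K(X))$, and let $\hat g:\hat Y\to X$ be the normalization of $X$ in $M$.

The $K(X)$-embeddings $K(Y)\to M$ give distinct finite surjective morphisms $z_1,\dots,z_s:\hat Y\to Y$ with $g\circ z_i=\hat g$. The group $G$ permutes them. It acts transitively on the geometric fibres of $\hat g$ [Bo, V, §2], hence on the fibres of $\hat g^{\rm an}$.

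For a point $x$, choose $\hat x$ above it. The *$g$-list* $z_1(\hat x),\dots,z_s(\hat x)$ of $x$ is well defined up to order. Put
$$\nu_{g,x}=\frac1s\sum_i\delta_{z_i(\hat x)},\qquad g^*\rho=(\deg g)\int\nu_{g,x}\,d\rho(x).$$

* **(P1)** The family $\nu_{g,x}$ is weakly continuous in $x\in X^{\rm an}$ and commutes with extension of $K$. Its support is $g^{-1}(x)$. Continuity holds because $\hat g^{\rm an}$ is a quotient map of compact spaces.
* **(P2)** On closed points, the weight $w_g(z)=\nu_{g,g(z)}(\{z\})$ is upper semicontinuous. It equals $1/s$ outside a proper closed set. Both facts follow from $s\,w_g(z_1(\hat x))=\#\{i:z_i(\hat x)=z_1(\hat x)\}$.

Over a nontrivially valued algebraically closed field, the closed points of a dense Zariski open set are dense in $X^{\rm an}$. So $\nu_{g,x}$ is the only family that satisfies (P1) and is uniform on general closed fibres. In particular, for $Y$ normal,
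$$\nu_{g\circ h,x}=\int\nu_{h,z}\,d\nu_{g,x}(z). \tag{2}$$

If $g$ is flat and $X$ is arbitrary, $\nu_{g,x}$ is defined by the lengths of the fibres. Then (P1) and (P2) again hold (see [Gi, §§2, 6]), so the two definitions agree when both apply.

We will also use the following consequence of the normality of $X$.

* **(N)** A rational function on $X$ whose pull-back is regular along $\hat g^{-1}(x)$ is integral over $\mathcal O_{X,x}$, hence regular at $x$.

### A large field, and distances

Any set of complete extensions of $K$ embeds in a single one. So we may fix a complete algebraically closed $\Omega\supset K$, with $|\Omega^\times|=\mathbb R_{>0}$, such that $X(\Omega)\to X^{\rm an}$ is onto. By (P1), it suffices to prove our pointwise estimates on $X(\Omega)$.

In §§3–4 and §5.1, *points are $\Omega$-points*, and rational functions may have coefficients in $\Omega$. The closed subsets of $X$ that we construct are defined over $K$.

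Write points of $\mathbb P^r(\Omega)$ with $\max|x_i|=1$, and put
$$\operatorname{dist}(x,y)=\max_{i,j}|x_iy_j-x_jy_i|,\qquad v=-\log\operatorname{dist},\qquad B(x,t)=\{y:v(x,y)\ge t\}.$$
Balls are taken in the variety under consideration. The distance is an ultrametric, invariant under $GL_{r+1}(\Omega^\circ)$, where $\Omega^\circ$ is the valuation ring. When it is less than $1$, it equals $\max_i|x_i-y_i|$ for suitably scaled coordinates.

For morphisms of projective varieties we have the following inequalities, with constants independent of the points.

* **(L1)** $v(g(x),g(y))\ge v(x,y)-C$.
* **(L2)** If $g(Z)\subset W$, then $\ell_Z\le\ell_W\circ g+C$.
* **(L3)** If $\bigcap_i g_i^{-1}(W_i)\subset g^{-1}(E)$, then $\min_i\ell_{W_i}\circ g_i\le C\,\ell_E\circ g$.

For a diagonal one may take $\ell=1+v$. These are standard properties of local heights [Si, §2]. To prove them, cover the source by finitely many bounded subsets of affine charts and use the inclusions of ideals; for (L3) the inclusion comes from the Nullstellensatz.

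In particular, if $f(E)\subset E$, then
$$\ell_E(z)\le\ell_E(x)+Cn\qquad\text{for } z\in f^{-n}(x). \tag{3}$$

## 3. Nearby points have nearby preimages

Call two lists *$t$-close* if they can be ordered so that corresponding entries satisfy $v\ge t$.

**Lemma 1.** *Let $g:Y\to X$ be as in §2, with $X$ normal, and put $q=q(g)$. Let $E\subsetneq X$ be closed. Suppose that no point occurs more than $\kappa$ times in the $g$-list of a point outside $E$.*

*Then there is $C$ such that, for $x\notin E$ and $t\ge1$, the $g$-lists of $x$ and $y$ are $t$-close whenever*
$$v(x,y)\ge q\kappa t+C\ell_E(x).$$

*Proof.* We may assume that $\kappa$ is an integer. Embed $Y$ in a projective space. Let $w_i$ be the point obtained from $z_i(\hat x)$ by raising its coordinates to the power $q$. This operation raises distances to the power $q$. Consider the form
$$F_x(u)=\prod_{i=1}^s\langle u,w_i\rangle,\qquad\|F_x\|=1.$$

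The map $\hat x\mapsto[F_x]$ is a $G$-invariant morphism from $\hat Y$ to a projective space. The ratios of the coefficients of $F_x$ are $G$-invariant, and they are separable over $K(X)$ by the choice of $q$. So they lie in $K(X)$. By (N), $x\mapsto[F_x]$ is a morphism on $X$, and (L1) applies to it.

Let $\sigma(x)$ be the least diameter of a sublist of length $\kappa+1$ of the $g$-list of $x$. If $\kappa\ge s$, put $\sigma(x)=1$. Any $\kappa+1$ of the $z_i$ can coincide only above $E$. So (L3) gives
$$-\log\sigma(x)\le C'\ell_E(x).$$
Put $\rho_0=e^{-qt}$. If $C$ is large enough, the hypothesis on $v(x,y)$ therefore gives, after scaling $F_y$ by a unit,
$$\|F_x-F_y\|<\rho_0^\kappa\,\sigma(x)^{qs}. \tag{4}$$

Let $a$ be any point of the projective space. Make an isometric linear change of coordinates so that $a=[1:0:\dots:0]$. For $0<\rho\le1$, let $\|\cdot\|_\rho$ be the Gauss norm with weight $\rho$ on $u_0$ and weight $1$ on the other variables. It is multiplicative and at most $\|\cdot\|$, and
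$$\|F_x\|_\rho=\prod_i\max\big(\rho,\operatorname{dist}(a,w_i)\big).$$

At most $\kappa$ indices satisfy $\operatorname{dist}(a,w_i)<\sigma(x)^q$. Hence $\|F_x\|_\rho\ge\rho^\kappa\sigma(x)^{qs}$. By (4), $\|F_x\|_\rho=\|F_y\|_\rho$ for all $\rho\in[\rho_0,1]$.

The right derivative of $\log\|F_x\|_\rho$ with respect to $\log\rho$, at $\rho_0$, is the number of $i$ with $\operatorname{dist}(a,w_i)\le\rho_0$. So the lists of $q$-th powers attached to $x$ and $y$ have equally many entries in each closed ball of radius $\rho_0$. These balls form a partition, and the lemma follows. ∎

From now until the end of §5, $X$ and $f$ are as in Theorem A. The next lemma is an elementary substitute for the theory of asymptotic multiplicities of Favre and Dinh (see [Di], [Gi, §4]).

**Lemma 2.** *Let $Z\subsetneq X$ be closed and $\varepsilon>0$. There are a closed $E\subsetneq X$ with $f(E)\subset E$ and a constant $C$ such that*
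$$\#\{0\le j<n:f^j(z)\in Z\}\le\varepsilon n+C\qquad\text{whenever } f^n(z)\notin E.$$

*Proof.* We use induction on $\dim Z$; the empty set is trivial. Dividing $\varepsilon$ by the number of components, we may assume that $Z$ is irreducible.

If $f^i(Z)\subset Z$ for some $i\ge1$, take $E=\bigcup_{0\le j<i}f^j(Z)$. Then there are no visits to $Z$.

Otherwise choose an integer $a\ge2/\varepsilon$. The set $Z'=\bigcup_{i=1}^a(Z\cap f^{-i}(Z))$ has smaller dimension than $Z$. A visit to $Z\setminus Z'$ is followed by $a$ steps outside $Z$, so there are at most $\varepsilon n/2+1$ such visits. Apply the induction hypothesis to $Z'$ and $\varepsilon/2$. ∎

**Proposition 3.** *Let $\theta>\iota(f)$. There are a closed $E\subsetneq X$ with $f(E)\subset E$ and a constant $C$ with the following property. For $x\notin E$, $t\ge1$ and $n\ge0$, the $f^n$-lists of $x$ and $y$ are $t$-close whenever*
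$$v(x,y)\ge C\theta^n\big(t+\ell_E(x)\big).$$

*Proof.* Let $s$ be the separable degree of $f$. Choose $\varepsilon>0$ and $\theta_1$ with $\iota(f)s^\varepsilon<\theta_1<\theta$. Let $Z$ be a proper closed set outside which $w_f=1/s$, and let $E$ be given by Lemma 2.

By (2), the number of occurrences of $z$ in the $f^n$-list of a point $f^n(z)\notin E$ is
$$\prod_{j<n}s\,w_f(f^j(z))\le s^{\varepsilon n+C}.$$
Fix $N\geq1$ with $q(f^N)s^{\varepsilon N+C}\le\theta_1^N$.

Write $n=Nj+i$ with $0\le i<N$. By (3), all preimages of $x$ of order at most $n$ lie outside $E$ and satisfy $\ell_E\le R$, where $R=\ell_E(x)+C'n$. For a large constant $C_1$, put
$$t_0=C_1(t+R),\qquad t_{a+1}=\theta_1^Nt_a+C_1R .$$

Suppose that $v(x,y)\ge t_j$. Apply Lemma 1 for $f^N$ successively $j$ times, each time to all matched pairs. By (2), the $f^{Nj}$-lists of $x$ and $y$ are $t_0$-close. One more application, for $f^i$ with $\kappa=s^i$, shows that the $f^n$-lists are $t$-close. Finally,
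$$t_j\le C_2\theta_1^n(t+R)\le C_3\theta^n(t+\ell_E(x)).\qquad∎$$

## 4. A Harnack inequality

For a nonzero rational function $H$ on $X_\Omega$, let $\deg H=(\operatorname{div}_\infty H\cdot L^{k-1})$ be the degree of its polar divisor.

**Proposition 4.** *There is a constant $C$, depending only on $X\subset\mathbb P^r$, with the following property. Let $t\ge1$. Suppose that on each of the balls $B(x,t)$ and $B(y,t)$, the function $H$ is regular and $|H|$ is a nonzero constant. Then*
$$\big|\log|H(x)|-\log|H(y)|\big|\le C\,t\deg H .$$

*Proof.* We may assume that $H$ is nonconstant. Put $\delta=\deg H$. Fix a finite linear projection $\pi:X\to\mathbb P^k$, of degree $b$. Let $\chi(T)$ be the characteristic polynomial of $H$ over $\Omega(\mathbb P^k)$. Let $a_b$ be a form with divisor $\pi_*\operatorname{div}_\infty H$; it has degree $\delta$.

For $c\in\Omega$, the function $\chi(c)$ is the norm of $c-H$. By [Fu, Proposition 1.4], its divisor is $\pi_*\operatorname{div}(c-H)\ge-\pi_*\operatorname{div}_\infty H$. Interpolating in $c$ gives
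$$a_b\,\chi(T)=\sum_{j=0}^ba_jT^j,$$
where all the $a_j$ are forms of degree $\delta$, and $a_0a_b\ne0$. Consider the convex piecewise affine function
$$\tau(u)=\max_j\big(\log\|a_j\|+ju\big).$$
Call its points of non-differentiability *corners*. The proposition follows from the next two steps, the first being applied to both $x$ and $y$.

*Step 1: the number $u_0=\log|H(x)|$ lies within $C_1t\delta$ of a corner.*

Apply Lemma 1 to $\pi$, with $E=\emptyset$ and $\kappa=b$. It gives a constant $C_1$ such that $B(\pi(x),C_1t)\subset\pi(B(x,t))$.

Choose isometric coordinates with $\pi(x)=[1:0:\dots:0]$. The supremum of $|a_j|$ on $B(\pi(x),C_1t)$ is a weighted Gauss norm, so it lies between $e^{-C_1t\delta}\|a_j\|$ and $\|a_j\|$. The residue field is infinite and the radius belongs to $|\Omega^\times|$, so all these suprema are attained at a common point. Write this point as $\pi(x_1)$ with $x_1\in B(x,t)$. Then
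$$\sum_ja_j(\pi(x_1))H(x_1)^j=0,\qquad\log|H(x_1)|=u_0. \tag{5}$$

Suppose that no corner lies within $C_1t\delta$ of $u_0$. Then one term, of index $j$, realizes $\tau$ on an interval $[u_0-R,u_0+R]$ with $R>C_1t\delta$. Distinct terms have slopes differing by at least $1$. So at $u_0$ this term exceeds every other by at least $R$. The $j$-th summand in (5) is then strictly larger in absolute value than all the others, which is impossible.

*Step 2: any two corners differ by at most $C_2\delta$.*

This is an inequality of Izumi type (compare [BFJ]). We reduce it to a fixed curve.

Take a complete algebraically closed $\Omega'\supset\Omega$ and vectors $\alpha,\beta\in(\Omega'^\circ)^{k+1}$ whose $2k+2$ coordinates have algebraically independent residues over the residue field of $\Omega$. For any form $a$ over $\Omega$, the polynomial $a(\alpha+w\beta)\in\Omega'[w]$ has Gauss norm $\|a\|$.

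The line $w\mapsto[\alpha+w\beta]$ is a geometric generic line of $\mathbb P^k_\Omega$. Its preimage under $\pi$ is irreducible by Bertini's irreducibility theorem, which holds in every characteristic [Jo, §I.6]. Let $\Gamma$ be the normalization of the reduced preimage. It is a smooth connected projective curve over $\Omega'$, with $[\Omega'(\Gamma):\Omega'(w)]\le b$. Let $\Xi\subset\Gamma^{\rm an}$ be the finite set of points above the Gauss point of the line. These points are of type 2. Neither $\Gamma$ nor $\Xi$ depends on $H$.

The generic point of $\Gamma$ maps to the generic point of $X_\Omega$. So $H$ pulls back to a nonzero rational function $h$ on $\Gamma$. The roots of
$$\sum_ja_j(\alpha+w\beta)\,T^j\in\Omega'(w)[T]$$
are the values of $H$ on the geometric fibre of $\pi$ over the generic point of the line. By irreducibility, they are the conjugates of $h$ over $\Omega'(w)$. By the theory of Newton polygons, every corner of $\tau$ therefore equals $\log|h(\xi)|$ for some $\xi\in\Xi$.

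If $h$ is constant, there is only one corner. Otherwise, the displayed polynomial shows that $w$ has degree at most $\delta$ over $\Omega'(h)$. So $h:\Gamma\to\mathbb P^1$ has degree at most $b\delta$.

Any two points of type 2 in $\Gamma^{\rm an}$ are joined by a path of finite length. Along it, $\log|h|$ is piecewise affine, with slopes at most $\deg h$ in absolute value. Indeed, by the slope formula [BPR, Theorem 5.15], the slopes form an acyclic flow of total strength $\deg h$ from the zeros of $h$ to its poles. So we may take $C_2$ to be $b$ times the diameter of $\Xi$. ∎

## 5. Proof of Theorem A

Put $\Lambda\varphi(x)=\nu_{f,x}(\varphi)$. This is a positive operator on $C^0(X^{\rm an})$ with $\Lambda1=1$. By (2), $\Lambda^n\varphi(x)=\nu_{n,x}(\varphi)$.

### 5.1. The main estimate

Call a function (1) *$(m,t)$-basic* if the $P_j$ have degree $m$, $c_j\|P_j\|\le1$, $t\ge1$, and $\varphi>-t$ on $X^{\rm an}$. Every function (1) is basic up to an additive constant.

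Fix $1<\lambda<d(f)/\iota(f)$. Choose $\theta$ with $\iota(f)<\theta<d(f)/\lambda$, so that
$$\theta^n\Delta_nD^{-n}=O(\lambda^{-n}).$$
Let $E=E_\lambda$ be given by Proposition 3.

**Proposition 5.** *There is $C$ such that, for every $(m,t)$-basic $\varphi$, all $n\ge0$ and all $x,y\notin E$,*
$$|\Lambda^n\varphi(x)-\Lambda^n\varphi(y)|\le Cm\lambda^{-n}\big(t+\ell_E(x)+\ell_E(y)\big).$$

*Proof.* Over $\Omega$ we may absorb the $c_j$ into the $P_j$. The set $S=f^{-n}(x)\cup f^{-n}(y)$ is finite and the residue field is infinite. So we can choose an $\Omega^\circ$-linear combination $P$ of the $P_j$, and a linear form $Q$ with $\|Q\|=1$, such that
$$|P|(z)=e^{\varphi(z)},\qquad|Q|(z)=1\qquad\text{for all } z\in S.$$
Put $h=P/Q^m$. We have $\|P\|\le1$ and $e^{\varphi(z)}>e^{-t}$. Hence, for each $z\in S$, the function $h$ is regular on $B(z,t)$ and $\log|h|=\varphi(z)$ there.

Let $H$ be the norm of $h$ under $f^n$. Its divisor is $f^n_*\operatorname{div}h$, so the projection formula gives $\deg H\le m\Delta_n$. On the cover attached to $f^n$ in §2, $H$ pulls back to
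$$\prod_i(h\circ z_i)^{D^n/s^n},$$
where $s$ is the separable degree of $f$.

Put $t'=C\theta^n(t+\ell_E(x)+\ell_E(y))$, with $C\geq1$ as in Proposition 3. If $x_1\in B(x,t')$, the $f^n$-lists of $x$ and $x_1$ are $t$-close. By (N), $H$ is regular at $x_1$, and the product formula above gives
$$\log|H(x_1)|=D^n\Lambda^n\varphi(x).$$
The same holds with $y$ in place of $x$. Proposition 4 now gives
$$D^n|\Lambda^n\varphi(x)-\Lambda^n\varphi(y)|\le C't'm\Delta_n .$$
The claim follows from the choice of $\theta$. ∎

### 5.2. The measure, and part 2

Let $\varphi$ be $(m,t)$-basic and $x\notin E$. The number $\Lambda^{n+1}\varphi(x)$ is an average of $\Lambda^n\varphi$ over $f^{-1}(x)$. So (3) and Proposition 5 give
$$|\Lambda^{n+1}\varphi(x)-\Lambda^n\varphi(x)|\le Cm\lambda^{-n}(t+\ell_E(x)).$$
Hence $\Lambda^n\varphi(x)$ converges. By Proposition 5, the limit does not depend on $x$. It does not depend on $\lambda$ either, since $x$ can be chosen outside any two of the sets $E_\lambda$.

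The limit is a positive linear functional of norm one on test functions. It therefore defines a Radon probability measure $\mu$. Summing the geometric series gives
$$|\Lambda^n\varphi(x)-\mu(\varphi)|\le Cm\lambda^{-n}\big(t+\ell_E(x)\big). \tag{6}$$
This proves part 2.

By density, $\Lambda^n\psi(x)\to\mu(\psi)$ for every continuous $\psi$ and every $x\notin E^{\rm an}$. Applying this to $\Lambda\psi$ gives $\mu(\Lambda\psi)=\mu(\psi)$, that is, $f^*\mu=D\mu$. Since $\Lambda(\psi\circ f)=\psi$, we also get $f_*\mu=\mu$.

### 5.3. Part 3

Let $Z\subsetneq X$ be closed, with $\ell_Z$ defined by forms $P_j$ of degree $m$. For $t\ge1$, the function
$$1-\min(\ell_Z,t)=\log\max_{i,j}\big(|P_j|,\ e^{1-t}|x_i^m|\big)$$
is $(m,t)$-basic. So (6) gives
$$\mu\big(\min(\ell_Z,t)\big)\le\nu_{n,x}(\ell_Z)+Cm\lambda^{-n}\big(t+\ell_E(x)\big). \tag{7}$$

Fix $n$ and choose $x\notin E\cup f^n(Z)$. Divide (7) by $t$ and let $t\to\infty$. This gives $\mu(Z^{\rm an})\le Cm\lambda^{-n}$ for every $n$, so $\mu(Z^{\rm an})=0$.

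Next take $Z=E$, $t=\lambda^n$ and a fixed $x\notin E$. By (3) and (7), $\mu(\min(\ell_E,\lambda^n))=O(n+1)$. For a test function $\varphi$, part 2 then gives
$$\|\Lambda^n\varphi-\mu(\varphi)\|_{L^1(\mu)}\le C_\varphi\,\mu\big(\min(1,\lambda^{-n}\ell_E)\big)=O\big((n+1)\lambda^{-n}\big).$$
The factor $n+1$ can be dropped, because $\lambda$ ranges over an open interval. The mixing estimate follows from the identity
$$\mu(\varphi\cdot\psi\circ f^n)=\mu\big(\Lambda^n(\varphi\cdot\psi\circ f^n)\big)=\mu(\psi\,\Lambda^n\varphi).$$

### 5.4. Part 1

Fix one $\lambda$, and keep $E=E_\lambda$. Put
$$E^{(n)}=\{x:f^{-n}(x)\subset E\}.$$
The preimage of this set in the cover attached to $f^n$ is $\bigcap_iz_i^{-1}(E)$. So $E^{(n)}$ is closed and defined over $K$. Since $f$ is onto and $f(E)\subset E$, the sets $E^{(n)}$ decrease. Thus there is $N\ge1$ such that $E^{(n)}$ equals a fixed set $\mathcal E\subset E$ for all $n\ge N$.

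From $f^{-1}(E^{(N+1)})\subset E^{(N)}$ we get $f^{-1}(\mathcal E)\subset\mathcal E$. The decreasing sequence $f^{-n}(\mathcal E)$ is stationary, and $f$ is onto. Hence $f^{-1}(\mathcal E)=\mathcal E$.

On the cover attached to $f^N$, (L3) gives
$$\min_{z\in f^{-N}(x)}\ell_E(z)\le C_0\,\ell_{\mathcal E}(x). \tag{8}$$

Let $x\in X(\Omega)\setminus\mathcal E$. Consider the random backward orbit in which $x_0=x$ and $x_{i+1}$ has law $\nu_{N,x_i}$ given $x_i$. Call step $i$ *good* if $\ell_E(x_{i+1})\le C_0\ell_{\mathcal E}(x_i)$. By (8), each step is good with conditional probability at least $D^{-N}$.

If one of the first $j$ steps is good, apply (3) to $\mathcal E$ before that step and to $E$ after it. This gives $\ell_E(x_j)\le C(\ell_{\mathcal E}(x)+j)$.

Now $\Lambda^n\varphi(x)$ is the expectation of $\Lambda^{n-Nj}\varphi(x_j)$. Taking $j=\lfloor n/(2N)\rfloor$ and using part 2, we obtain
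$$|\Lambda^n\varphi(x)-\mu(\varphi)|\le C_\varphi\lambda^{-n/2}\big(\ell_{\mathcal E}(x)+n\big)+2\|\varphi\|_\infty(1-D^{-N})^j .$$
This is the estimate of part 1, with some $\gamma>1$ independent of $\varphi$.

If $\rho(\mathcal E^{\rm an})=0$, dominated convergence gives $D^{-n}f^{n*}\rho\to\mu$. Conversely, each $D^{-n}f^{n*}\rho$ gives mass $\rho(\mathcal E^{\rm an})$ to the compact set $\mathcal E^{\rm an}$. So convergence to $\mu$ forces $\rho(\mathcal E^{\rm an})\le\mu(\mathcal E^{\rm an})=0$.

Finally, let $W\subsetneq X$ be closed and totally invariant. If $x\in W\setminus\mathcal E$, then all the $\nu_{n,x}$ are carried by $W^{\rm an}$, and so is their limit $\mu$. This contradicts part 3. Hence $W\subset\mathcal E$.

### 5.5. Part 4

Let $U$ be an open set meeting $\operatorname{supp}\mu$, and let $y\notin\mathcal E^{\rm an}$. Then $\liminf_n\nu_{n,y}(U)\ge\mu(U)>0$, so $y\in f^n(U)$ for large $n$.

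Conversely, suppose that $f(z)\in\operatorname{supp}\mu$. If $\psi\ge0$ is continuous and $\psi(z)>0$, then $\Lambda\psi(f(z))>0$, so $\mu(\psi)=\mu(\Lambda\psi)>0$. Thus $z\in\operatorname{supp}\mu$. The open set $U=X^{\rm an}\setminus\operatorname{supp}\mu$ is therefore forward invariant. Its iterates miss $\operatorname{supp}\mu\setminus\mathcal E^{\rm an}$, which is nonempty by part 3.

### 5.6. Part 5

Give the polarization its canonical metric, so that $f^*\overline{\mathcal L}\simeq\overline{\mathcal L}^{\,d}$. The Chambert-Loir measure $\mu'$ is $c_1(\overline{\mathcal L})^k$, normalized to have mass one. We use two standard facts about such measures ([CL], [CT], [BE, §8]):

* they give no mass to proper closed subvarieties;
* $g_*c_1(g^*\overline{\mathcal L})^k=(\deg g)\,c_1(\overline{\mathcal L})^k$ for finite surjective $g$.

Let $\hat f$ be the cover attached to $f$, and let $\hat\mu$ be the normalization of $c_1(\hat f^*\overline{\mathcal L})^k$. Since $\hat f^*\overline{\mathcal L}\simeq z_i^*\overline{\mathcal L}^{\,d}$, we have $\hat f_*\hat\mu=(z_i)_*\hat\mu=\mu'$ for every $i$. Therefore
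$$\mu'(\Lambda\psi)=\frac1s\sum_i\hat\mu(\psi\circ z_i)=\mu'(\psi).$$
So $f^*\mu'=D\mu'$. As $\mu'(\mathcal E^{\rm an})=0$, part 1 gives $\mu'=\mu$. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

If $Y_0$ is a point there is nothing to prove. Otherwise, let $\eta:\tilde Y\to Y_0$ be the normalization, and let $g$ be the lift of $f^m|_{Y_0}$ to $\tilde Y$. The map $g$ is polarized of degree $d$. Its topological degree is a power of $d$, so $g$ is separable. Theorem A gives a measure $\tilde\mu$ and an exceptional set $\tilde{\mathcal E}$ for $g$.

We claim that, for all $\tilde y\in\tilde Y^{\rm an}$ and all $n$,
$$\eta_*\nu_{g^n,\tilde y}=\nu_{f^{mn},\eta(\tilde y)} . \tag{9}$$
The right side uses the multiplicities of $f$ on $X$. By (P1) we may assume that $K$ is nontrivially valued. By (P2), the weight of $f^{mn}$ is constant on the closed points of a dense open subset of $Y_0$. Since $f^{-mn}(Y_0)=Y_0$ and $\eta$ is birational, both sides of (9) are the uniform measure on $f^{-mn}(\eta(\tilde y))$ for a general closed point $\tilde y$. Continuity and density give (9).

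Put $W_0=\eta(\tilde{\mathcal E})$. Taking supports in (9) shows that $f^{-m}(W_0)=W_0$. So $W=\bigcup_{0\le j<m}f^{-j}(W_0)$ is totally invariant, and $\dim W<\dim Y_0$. By the minimality of $Y$, we have $x\notin W^{\rm an}$. Hence a lift $\tilde x$ of $x$ lies outside $\tilde{\mathcal E}^{\rm an}$.

By (9) and Theorem A, $\nu_{mn,x}\to\eta_*\tilde\mu$. By part 5 and the projection formula, this limit is the Chambert-Loir measure of $f^m|_{Y_0}$.

For the rate, embed $\tilde Y$ by the complete linear system of a power of $\eta^*L$. Then test functions on $X$ pull back to test functions on $\tilde Y$, and part 1 applies. ∎

## 7. Proof of Theorem C

**The abelian variety.** The roots of $T^2-pT+p^3$ are non-real Weil $p^3$-numbers. In $\mathbb Z_p$ this polynomial has roots $\alpha_1$ and $\alpha_2$, of valuations $1$ and $2$. By Honda–Tate theory [Ta], there is an abelian threefold $A$ over $\mathbb F_{p^3}$ whose Frobenius endomorphism $F$ satisfies
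$$F^2-pF+p^3=0 .$$
Its Newton slopes are $1/3$ and $2/3$, each with multiplicity three.

A nonzero abelian subvariety of $A_K$ has a symmetric Newton polygon with integral break points, so it has dimension three. Thus $A_K$ is simple. No slope is zero, so $[p]$ is bijective on $A(K)$. The map $[p]$ is flat, and it is polarized of degree $p^2$ by a symmetric ample line bundle. For $x\in A(K)$, the measure $\nu_{n,x}$ is the Dirac mass at $p^{-n}x$.

Fix an effective divisor $V\subset A$ through the origin, defined over $\mathbb F_{p^3}$. Then $F^{-1}(V)=V$ as sets.

**An eigenvector of Frobenius on $V$.** The ring $\mathbb Z_p$ acts on the formal group $\hat A$ over $\overline{\mathbb F}_p$. Let $Z_i\subset\hat A$ be the kernel of $F-\alpha_i$. Consider
$$\hat A\to Z_1\times Z_2,\qquad z\mapsto\big((F-\alpha_2)z,\ (F-\alpha_1)z\big).$$
Its composition with subtraction is multiplication by $\alpha_1-\alpha_2$, which is finite. So the displayed map is finite, and $\dim Z_1+\dim Z_2\ge3$.

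Choose $a\in\{1,2\}$ with $\dim Z_a\ge2$. The intersection of $Z_a$ with $V$ has positive dimension. Normalizing a formal curve in it gives a nonzero point with values in $\overline{\mathbb F}_p[[T]]$. Substitute for $T$ a nonzero element of $K$ of absolute value less than $1$. We obtain a point $y\ne0$ in the formal group of $A(K)$ with
$$y\in V(K),\qquad Fy=p^auy,\qquad\text{where } u=\alpha_a/p^a\in\mathbb Z_p^\times .$$

The point $y$ is not torsion, since it lies in a $\mathbb Z_p$-module without $p$-torsion. The map $c\mapsto cy$ from $\mathbb Z_p$ to $A(K)$ is continuous.

The algebraic number $u$ has complex absolute value $p^{3/2-a}\ne1$, so it is not a root of unity. Hence the closure $U$ of $u^{\mathbb Z}$ is an open subgroup of $\mathbb Z_p^\times$.

**Choice of the point.** For each $j$, the set $\{u^{-n}:n\ge j\}$ is dense in $U$. So the elements $c\in U$ such that
$$c\equiv u^{-n}\pmod{p^{3n}}\quad\text{for infinitely many } n\geq 1 \tag{10}$$
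form a dense $G_\delta$.

Let $W\subsetneq A$ be closed and defined over $\overline{\mathbb F}_p$. The set $\{c\in U:cy\in W\}$ is closed. It has empty interior, because every coset of $p^N\mathbb Zy$ is Zariski dense in the simple abelian variety $A_K$. There are countably many such $W$. By Baire's theorem, we can choose $c$ satisfying (10) such that $x=cy$ lies in none of them.

The point $x$ lies in no proper totally invariant closed subset of $A_K$. Indeed, $[p]$ permutes the components of such a set. Periodic points of a polarized endomorphism are Zariski dense [Fa, Theorem 5.1], so each component contains a dense set of torsion points. These are defined over $\overline{\mathbb F}_p$, and so is the component.

**Failure of equidistribution.** For $n$ as in (10), write
$$p^{-an}x=y_n+e_n,\qquad y_n=p^{-an}(u^{-n}y),\qquad e_n=\frac{c-u^{-n}}{p^{an}}\,y .$$
We have $F^ny_n=y$, so $y_n\in V$. Also $e_n\in p^n\mathbb Z_p\,y$, so $e_n\to0$. By (L1) applied to the addition map, $v(p^{-an}x,y_n)\to\infty$. Hence $\ell_V(p^{-an}x)\to\infty$ along this sequence.

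The function $\psi=e^{-\ell_V}$ is continuous on $A_K^{\rm an}$ and positive off $V^{\rm an}$. We have shown that $\nu_{an,x}(\psi)\to0$ along a subsequence. The Chambert-Loir measure gives no mass to $V^{\rm an}$, so it gives $\psi$ a positive integral. Therefore $\nu_{n,x}$ does not converge to it.

Finally, $x$ defines a point of the analytification of $A$ over the trivially valued field $\overline{\mathbb F}_p$. This point lies on no proper subvariety. The function $\psi$ is defined over $\overline{\mathbb F}_p$, so by (P1) the same computation applies. ∎
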